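\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bS}{\overline{S}}
\newcommand{\bD}{\overline{D}}
\newcommand{\ord}{\operatorname{ord}}
\begin{document}

\title{Second-Order Algebraic Differential Equations with the Painlev\'e Property or with One Meromorphic Solution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The equation $F(t,u,u',u'')=0$, where $F$ is a polynomial of arbitrary degree in $u,u',u''$, is classified by means of its polar divisor. If it has no movable branching, then it is birationally equivalent to a Painlev\'e equation or to the inhomogeneous Picard equation, or it is integrable by linear equations and abelian functions. The same conclusion holds if it has one admissible meromorphic solution which satisfies no equation of lower order; this extends Malmquist's theorem to the second order. Bank's conjecture on the growth of meromorphic solutions follows.

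\medskip\noindent
{\bf Mathematics Subject Classification.} 34M55, 34M05, 30D35, 14J26

\medskip\noindent
{\bf Abbreviated Title.} Second-Order Equations of Painlev\'e Type
\end{abstract}

\section{Introduction}

The subject of this paper is the general algebraic differential equation of the second order,
\begin{equation}\label{F}
F(t,u,u',u'')=0 .
\end{equation}
Here $F$ is a polynomial in $u,u',u''$ which involves $u''$. Its coefficients lie in the algebraic closure $\K$ of a differential field $k\supset\C$ of meromorphic functions of $t$, and it is irreducible over $\K$. Its degree is unrestricted.

Our point of departure is the degenerate third Painlev\'e equation,
\begin{equation}\label{dp3}
u''=\frac{(u')^2}{u}-\frac{u'}{t}+\frac{-8\varepsilon u^2+2ab}{t}+\frac{b^2}{u},
\end{equation}
for which Kitaev and Vartanian obtained connection formulae \cite{KV}. They also list two equations of the second degree in the highest derivative whose solutions are expressed through those of Equation~(\ref{dp3}). Such equations need no separate asymptotic theory. It is an old question whether this is the rule, or whether an equation of higher degree with single-valued solutions can define a new transcendent. We prove that it cannot.

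For equations of the first order everything is known. Fuchs and Poincar\'e found all those without movable branch points \cite{Ince}. By the theorem of Malmquist, proved in full generality by Eremenko \cite{Er}, one meromorphic solution which grows faster than the coefficients already places an equation on their list. Gol'dberg showed that, for rational coefficients, all meromorphic solutions have finite order \cite{La}.

For the second order, Painlev\'e and Gambier treated the equations of the first degree in $u''$ \cite{Ince}. Chazy and Bureau \cite{Bur} examined classes of the second degree, and Cosgrove and Scoufis \cite{CS,Co} settled the binomial equations $(u'')^n=R(t,u,u')$. The geometric theory of Okamoto \cite{Ok}, Sakai \cite{Sa}, and Saito, Takebe and Terajima \cite{STT} derives the Painlev\'e equations from a class of rational surfaces, which it takes as given. Theorems of Malmquist type have been obtained for special forms of $F$; see \cite{La,GLS,HW}. The analogue of Gol'dberg's estimate was conjectured by Bank \cite{Ba}; see also \cite{Ha,CH}.

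The closest earlier results known to us concern \emph{autonomous} equations. Guillot and Rebelo \cite{GR} classified the meromorphic vector fields on surfaces all of whose solutions are single-valued, and Guillot \cite{Gu} those with one such solution. The Painlev\'e transcendents do not occur there.

Equation~(\ref{F}) defines a field $L=\K(u,u',u'')$ of transcendence degree two over $\K$, with a derivation $v$ extending $d/dt$. Two equations are \emph{equivalent} if their differential fields are isomorphic over $\K$. A derivation is \emph{regular} on a variety if it preserves all local rings. The regular case is covered by a theorem of Matsuda and Buium.

\begin{proposition}[\cite{Mat,Bu}]\label{descent}
Let $V$ be a smooth projective variety over an algebraically closed differential field of characteristic zero, and let the derivation of the field extend to a regular derivation of $V$. Then $V$ is obtained by extension of scalars from a variety $V_0$ over the constants, and the derivation is the sum of the trivial one and a global vector field.
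\end{proposition}

\begin{remark}
The solutions are then $g(t)\cdot c$, where $c\in V_0$ and $g$ has a given logarithmic derivative in the algebraic group $\operatorname{Aut}^0V_0$. They are therefore obtained from linear equations and abelian functions. An extension of differential fields of transcendence degree one is of \emph{Fuchs type} if the derivation is regular on the corresponding smooth projective curve. After an algebraic extension of the coefficients, it is given by a Riccati equation, by $(w')^2=h\,(4w^3-g_2w-g_3)$ with $g_2'=g_3'=0$, or by $w'=0$. \hfill$\blacksquare$
\end{remark}

Our method is to regard $(L,v)$ as a surface over $\K$, with the polar divisor of $v$ in the role of the canonical divisor of a foliation. Several ideas are adapted from the theory of foliated surfaces. These are Seidenberg's reduction of singularities \cite{Se2}, carried out here with Newton polygons (cf.~\cite{Ca}), and McQuillan's nef models and refined tautological inequality \cite{Mc1,Mc2,Br}. The limit along a polar curve in Section~4 is Painlev\'e's $\alpha$-method, in the geometric form used in \cite{GR}.

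Section~2 attaches to Equation~(\ref{F}) a non-negative number $\bD^2$, and Section~3 states the results. The vanishing of $\bD^2$ is deduced from the Painlev\'e property in Section~4, and from one meromorphic solution in Section~5. Section~6 brings the equations with $\bD^2=0$ to normal form. The Appendix treats growth.

One matter is left open. When Equation~(\ref{F}) splits into two first-order equations of Fuchs type, single-valuedness imposes further local conditions at the singularities of the coefficients of the second one. We do not enumerate these conditions. They cannot lead to new functions.

\section{The Polar Divisor}

A \emph{model} is a smooth projective surface $S$ over $\K$ with function field $L$. Let $o\in S$ have local ring $\cO$ and maximal ideal $\fm=(x,y)$. Let $\partial$ be the extension of $d/dt$ with $\partial x=\partial y=0$. It preserves $\cO$, and
\[
v=\partial+v(x)\partial_x+v(y)\partial_y .
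\]
The least common denominator $f$ of $v(x)$ and $v(y)$ is the least element with $fv(\cO)\subset\cO$. These elements define an effective divisor $D=D_S$, the \emph{polar divisor}. Put $Z=fv$.

A curve $g=0$ is \emph{invariant} if $Z(g)\in(g)$. On an invariant component $C$ of $D$, the derivation $Z$ induces a non-zero $\K$-linear vector field $Z|_C$ with values in $\cO(D)$. A point $o\in D$ is \emph{singular} if $Z(\fm)\subset\fm$. Then $Z$ acts $\K$-linearly on $\fm/\fm^2$. The point is \emph{reduced} if the two eigenvalues are not both zero and their ratio is not a positive rational number. Two invariant components of $D$ can meet only at a singular point.

\begin{proposition}\label{res}
There is a model on which $D$ has simple normal crossings, all singular points are reduced, and every component of $D$ through a singular point is invariant.
\end{proposition}

\emph{Proof.} Choose a model and a simple normal crossing divisor $\Delta$ containing the support of $D$. All subsequent exceptional curves are added to $\Delta$. At a \emph{free} point, $\Delta=\{x=0\}$, and at a \emph{corner}, $\Delta=\{xy=0\}$, write respectively
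\[
Mv=M\partial+\alpha x\partial_x+\beta\partial_y,\qquad
Mv=M\partial+\alpha x\partial_x+\beta y\partial_y,
\]
where $M$ is the least monomial for which $\alpha,\beta\in\cO$. Call the point \emph{settled} if one of $M,\alpha,\beta$ is a unit, or if it is free and $\beta(0,y)$ has a simple zero. This does not depend on the coordinates. Since $M,\alpha,\beta$ have no common factor, only finitely many points are unsettled.

(1) \emph{All points can be settled.} At an unsettled point expand
\[
Mv=\sum x^iy^j\,(c_{ij}\partial+a_{ij}x\partial_x+b_{ij}y\partial_y).
\]
Here $i,j\ge0$, except that terms $b_{i,-1}$ may occur at a free point. The exponent of $M$ belongs to the support. Perform the point blow-ups given by a regular subdivision of the quadrant which refines the normal fan of the Newton polygon. Monomial substitutions do not change $\partial$, and in each new chart the monomial of one vertex divides all the others. Hence all new corners are settled.

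If the original point was free, the strict transform of $y=0$ meets $\Delta$ at a free point. The vertex of that chart divides $M$, so it has $j=-1$ or $j=0$, and this point is settled too. Thus any new unsettled point is free and lies in the open orbit of an exceptional curve.

It remains to prove termination for free points. Let $M=x^p$, and put
\[
h=\min\{\ord\alpha(0,y),\ \ord\beta(0,y)-1\}.
\]
At an unsettled point $p\ge1$ and $1\le h<\infty$. Consider the exceptional curve on which $x,y$ have coprime orders $d,e$. Its coordinate is $\xi=y^d/x^e$, and its local equation is a monomial $x_1$. Let $w$ be the least value of $di+ej$ on the support. If $w=dp$, the new $M$ is $1$ and the open orbit is settled. Otherwise the new exponent is $p_1=dp-w$, and the terms of weight $w$ are
\[
a\,x\partial_x+b\,y\partial_y=x_1^w\bigl(A(\xi)x_1\partial_{x_1}+B(\xi)\xi\partial_\xi\bigr).
\]
At $\xi=c\ne0$ one has $h_1=\min\{\ord_cA,\ord_cB-1\}$. Indeed, using $\xi-c$ as a coordinate changes the new $\beta$ only by a multiple of $x_1^{p_1}$.

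All terms of weight $w$ have $j\le h$, because $(0,h)$ is in the support. Up to monomial factors, $a$ and $b$ are therefore polynomials in $\xi$ of degrees at most $h/d$ and $(h+1)/d$. Now $a/x_1^w$ is a linear combination of $A$ and $B$, so $h_1\le h/d$ if $a\neq0$. If $a=0$, then $B=db/x_1^w$ and $h_1+1\le(h+1)/d$. In both cases $h_1\le h$. Equality forces $d=1$ and the presence of a term of weight $w$ with $j=h$, whence $w>0$ and $p_1<p$. So $(h,p)$ decreases lexicographically, and the process stops.

(2) \emph{Singular points.} Suppose that $x$ divides $M$ and the curve $x=0$ is not invariant. Then $x$ divides $\beta$, so at a settled point $\alpha$ is a unit. Hence $Z=Mv/x$ has $Z(x)=\alpha$, and the point is not singular. Consequently, at a singular point all branches of $\Delta$ are invariant, $Z=Mv$, and the eigenvalues $\alpha_0=\alpha(o)$ and $\lambda$ are not both zero.

Suppose that $\lambda/\alpha_0$ is a positive rational number. At a free point, one blow-up gives only settled points. Among them are a corner and at most one free singular point, whose ratio is $\lambda/\alpha_0-1$. So after finitely many steps only corners remain to be treated. At a corner, take a regular subdivision containing the ray through $(1,\lambda/\alpha_0)$. All new points are settled, and only corners can be singular. The eigenvalues at a new corner are the coordinates of $(\alpha_0,\lambda)$ in the basis of its cone, so their ratio is not positive. \hfill$\square$

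\medskip
Fix such a model $S$. At each singular point there are coordinates in which
\begin{equation}\label{local}
f=x^py^q,\qquad Z=f\partial+\alpha x\partial_x+\beta\partial_y,\qquad p\ge1,\quad q\ge0 .
\end{equation}
Here $\beta(o)=0$, $x\nmid\beta$, and $y\mid\beta$ if $q>0$. The eigenvalues are $\alpha_0=\alpha(o)$ and $\lambda=\beta_y(o)$.

\begin{lemma}\label{can}
If $\sigma\colon S'\to S$ is a sequence of point blow-ups, then $D_{S'}\ge\sigma^*D_S$.
\end{lemma}

\emph{Proof.} We check that one blow-up satisfies the inequality and keeps the singular points reduced. If $Z(\fm)\not\subset\fm$, then $Z$ acquires a simple pole on the exceptional curve. That curve carries one singular point, with eigenvalue ratio $-1$. If $Z(\fm)\subset\fm$ and $o\notin D$, then $v$ remains regular. At a reduced singular point the eigenvalues $\lambda_1,\lambda_2$ are distinct, so $Z$ lifts regularly and does not vanish along the exceptional curve. The new pairs of eigenvalues are $(\lambda_1,\lambda_2-\lambda_1)$ and $(\lambda_2,\lambda_1-\lambda_2)$, and they are reduced. \hfill$\square$

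\medskip
On a surface with quotient singularities we work in the smooth uniformising charts. These are \'etale in codimension one, so $v$ lifts to them and its polar divisor pulls back. Degrees on curves are understood in the orbifold sense. We use the fact that, in characteristic zero, every derivation preserves the maximal ideal of a singular point of a reduced curve or of a normal surface \cite{Se1}.

\begin{proposition}\label{nef}
There is a birational morphism $\pi\colon S\to\bS$ onto a projective surface with quotient singularities such that $\bD=\pi_*D$ is nef, $D\ge\pi^*\bD$, and the following hold.
\begin{enumerate}
\item[{\rm(a)}] At the image of each contracted curve, $Z(\fm)\not\subset\fm$ in the chart. The surface $\bS\setminus\bD$ is smooth.
\item[{\rm(b)}] If an irreducible curve $C$, with local equations $g$, is not invariant, then $(\bD+C)\cdot C\ge0$. Equality holds only if $Z(g)$ is a unit along $C$ in every chart.
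\item[{\rm(c)}] Invariant components of $\bD$ are smooth in the charts and do not meet one another at contracted points. For such a component,
\begin{equation}\label{adj}
\bD\cdot C=(K_{\bS}+C)\cdot C+n_C,
\end{equation}
where $n_C$ is the number of zeros of $Z|_C$, counted with multiplicity.
\end{enumerate}
\end{proposition}

\emph{Proof.} Suppose that $\bS$ has quotient singularities and that $D-\pi^*\bD$ is effective, with support equal to the exceptional locus. The identity map is an example. We first derive (a)--(c) from this assumption.

Suppose that $Z(\fm)\subset\fm$ in the chart at a contracted point. Then $\ord_\fm v(g)\ge\ord_\fm g-\ord_\fm f$ for all $g\in L$. The restriction of $\ord_\fm$ to $L$ is a multiple of $\ord_E$, for a curve $E$ on some blow-up $S'$ of $S$. So the coefficient of $E$ in $D_{S'}$ is at most its coefficient in the pull-back of $\bD$. But the centre of $E$ on $S$ lies in the support of $D-\pi^*\bD$, and this contradicts Lemma~\ref{can}.

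At a singular point of the surface $\bS\setminus\bD$, the derivation $v$ would preserve the maximal ideal. It would then preserve the radical $\fm$ of the ideal this generates in the chart, which has just been excluded. This proves (a).

In (b), the functions $Z(g)$ form a non-zero section of $\cO(\bD+C)|_C$. For (c), the union of the invariant branches of $\bD$ at a contracted point carries a derivation which does not preserve the maximal ideal, so this union is smooth. Equation~(\ref{adj}) is the degree formula for the section $Z|_C$ of $T_C(\bD)$.

Now let $\bD\cdot C<0$ for some irreducible curve $C$. Then $C\subset\bD$ and $C^2<0$. By (b), $C$ is invariant. By (c), for small $\eta>0$ the pair $(\bS,(1-\eta)C)$ is Kawamata log terminal and $(K_{\bS}+(1-\eta)C)\cdot C<0$. Hence $C$ can be contracted, and the result is a projective log terminal surface, that is, one with quotient singularities \cite[Theorem~3.7, Proposition~4.18]{KM}. The divisor $\bD$ exceeds the pull-back of its image by $(\bD\cdot C/C^2)\,C>0$, so our assumption persists. The Picard number drops at each step, and the process ends with $\bD$ nef. \hfill$\square$

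\section{Summary of Results}

The normal forms are the following.
\begin{enumerate}
\item[(I)] The derivation $v$ is regular on some model.
\item[(II)] There is a $v$-stable field $\K\subset L_0\subset L$, of transcendence degree one over $\K$ and algebraically closed in $L$, such that $L_0/\K$ and $L/L_0$ are of Fuchs type.
\item[(III)] $L=\K(U,V,U')$, where $V^2=U(U-1)(U-\varphi)$, and the elliptic integral $w=\int_\infty^U dU/V$ satisfies the inhomogeneous Picard equation
\begin{equation}\label{pic}
\varphi(1-\varphi)\frac{d^2w}{d\varphi^2}+(1-2\varphi)\frac{dw}{d\varphi}-\frac w4=g,
\qquad \varphi,g\in\K,\quad\varphi'\neq0 .
\end{equation}
\item[(IV)] $L=\K(U,U')$, where $U$ satisfies one of the six Painlev\'e equations, with constant parameters, in an independent variable $\varphi\in\K$, $\varphi'\ne0$.
\end{enumerate}
The left side of Equation~(\ref{pic}) is rational in $U,V,U',U''$ \cite{Man}. Type (IV) includes the degenerate forms of the third equation, such as Equation~(\ref{dp3}). Types (I) and (II) are integrated as in Remark~1.1.

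We say that Equation~(\ref{F}) has the \emph{Painlev\'e property} if there is a disc, on which its coefficients are holomorphic, with the following property. For a dense set of initial data over the disc, the local solution returns to itself along every closed path in the disc along which it can be meromorphically continued. Movable essential singularities and natural boundaries are not excluded.

\begin{theorem}\label{A}
Every equation~{\rm(\ref{F})} with the Painlev\'e property is of one of the types {\rm(I)--(IV)}.
\end{theorem}

Let $T(r,u)$ be the Nevanlinna characteristic. Write $s(r)$ for any quantity which is $o(T(r,u))$ outside a set of finite measure. A function $c$ is \emph{small} if $T(r,c)=s(r)$.

\begin{theorem}\label{B}
Let $u$ be a transcendental meromorphic function on $\C$, and let $k$ be either $\C(t)$ or the field of all small meromorphic functions. Suppose that $u$ satisfies Equation~{\rm(\ref{F})} and no algebraic differential equation of lower order over $k$. Then Equation~{\rm(\ref{F})} is of one of the types {\rm(I)--(IV)}.
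\end{theorem}

\begin{remark}
The only movable singularities in types (I), (III) and (IV) are poles. Thus, outside type (II), one meromorphic solution as in Theorem~\ref{B} forces the Painlev\'e property. \hfill$\blacksquare$
\end{remark}

\begin{theorem}[Bank's conjecture]\label{Cgrowth}
Let $u$ be meromorphic on $\C$ and satisfy a non-trivial polynomial equation in $t,u,u',u''$. Then $T(r,u)=O(\exp r^c)$ for some $c$.
\end{theorem}

All three theorems rest on an algebraic statement, proved in Section~6 independently of Sections~4 and~5. Let (II$'$) denote (II) without the condition that $L_0/\K$ be of Fuchs type.

\begin{theorem}\label{alg}
If $\bD^2=0$, then Equation~{\rm(\ref{F})} is of type {\rm(I)}, {\rm(II$'$)}, {\rm(III)} or {\rm(IV)}.
\end{theorem}

\section{Calculation of $\bD^2$ from the Painlev\'e Property}

Assume the Painlev\'e property. The constructions of Section~2 involve finitely many elements of $\K$. After shrinking the disc, these are holomorphic, and the non-zero ones have no zeros. Then $S$ is a family of complex surfaces and $v$ is a meromorphic vector field on it.

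A solution in this family which fails to close up along a loop avoiding $D$ has a neighbourhood of solutions which also fail to close up. Since the family is birational to $F=0$, no such solution exists.

\begin{proposition}\label{inv}
Every component of $D$ is invariant.
\end{proposition}

\emph{Proof.} Let $x=0$ be a non-invariant component, of multiplicity $m\ge1$. Near a general point of it, $dy/dx$ is holomorphic and $dt/dx$ is $x^m$ times a unit. So the integral curve through this point has $t-t_0\sim cx^{m+1}$, and $x$ is branched at $t_0$. \hfill$\square$

\begin{proposition}\label{ratio}
At every singular point~{\rm(\ref{local})}, $\lambda\ne0$ and $\alpha_0/\lambda$ is a non-positive rational number. It is negative if $q>0$.
\end{proposition}

\emph{Proof.} Take $y$ as the independent variable, and substitute $x=\epsilon X$, $t=t_0+\epsilon^pT$. Then
\begin{equation}\label{alpha}
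\frac{dX}{dy}=\frac{\alpha X}{\beta},\qquad\frac{dT}{dy}=\frac{X^py^q}{\beta}.
\end{equation}
For $y$ in a small punctured disc, this system is holomorphic at $\epsilon=0$. There $\alpha$ and $\beta$ are evaluated at $(t_0,0,y)$, and a solution with $X\ne0$ satisfies
\begin{equation}\label{aff}
\frac{T_{yy}}{T_y}=\frac{p\alpha}{\beta}+\frac qy-\frac{\beta_y}{\beta}.
\end{equation}

We claim that $T$ cannot take the same value at the ends of a path joining distinct points $y_1,y_2$ of the punctured disc. Suppose it does. Since $T_y\neq0$, the same is true for small $\epsilon\ne0$ after a slight displacement of $y_2$. The image of the path in the $t$-plane is then a small loop. Along it $x$ and $y$ are holomorphic functions of $t$, and $y$ does not return to its initial value. This is impossible.

If $\lambda=0$, then $\alpha_0\neq0$, and the right side of Equation~(\ref{aff}) is $cy^{-l}(1+O(y))$ with $c\ne0$ and $l\ge2$. For $y_n\to0$,
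\[
\frac{T(y_n+y_n^l\zeta)-T(y_n)}{y_n^l\,T_y(y_n)}\longrightarrow\frac{e^{c\zeta}-1}{c}
\]
locally uniformly in $\zeta$. The limit is not injective, so Hurwitz's theorem contradicts the claim.

Thus $\lambda\ne0$, and $T_y$ is $y^{\rho-1}$ times a unit, where
\begin{equation}\label{rho}
\rho=q+p\,\alpha_0/\lambda
\end{equation}
is evaluated at $t_0$. If $\rho\notin\mathbb Q$, then $T=\mathrm{const}+\eta^\rho$ for a local coordinate $\eta$. Adding $2\pi i/\rho$ to $\log\eta$ preserves $T$ and changes $\eta$, again contradicting the claim. So $\alpha_0/\lambda$ is rational for every $t_0$, and hence constant. It is not positive because the point is reduced. If $q>0$, interchanging $x$ and $y$ gives $\alpha_0\neq0$. \hfill$\square$

\begin{theorem}\label{zeroA}
The Painlev\'e property implies $\bD^2=0$.
\end{theorem}

\emph{Proof.} By Proposition~\ref{inv}, $Z(f)/f$ is regular in every chart. On a component $C$ of $\bD$, consider the $1$-form whose value on $Z|_C$ is $Z(f)/f$. Multiplying $f$ by a unit $g$ adds $dg/g$ to this form. The forms therefore define a meromorphic connection on $\cO(\bD)|_C$, and their residues add up to $\bD\cdot C$. By Proposition~\ref{nef}(a), they are regular at contracted points. At a point~(\ref{local}) the form on $x=0$ is $(p\alpha/\beta+q/y)\,dy$, with residue~(\ref{rho}).

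Summing over the components with their multiplicities, one obtains
\[
\bD^2=\sum_{q=0}\frac{p^2\alpha_0}{\lambda}+\sum_{q>0}\frac{(p\alpha_0+q\lambda)^2}{\alpha_0\lambda},
\]
where the sums run over the singular points of $Z$ which remain on $\bS$. No term is positive, by Proposition~\ref{ratio}. On the other hand $\bD^2\ge0$, since $\bD$ is nef. \hfill$\square$

\medskip
Theorem~\ref{A} now follows from Theorem~\ref{alg}, once we check that $L_0/\K$ is of Fuchs type in case (II$'$). If $v$ had a pole on the curve of $L_0$, a solution on this curve would branch on reaching it, as in Proposition~\ref{inv}. Over the complement of finitely many points of the curve, $L$ is the function field of a smooth proper family of curves on which $v$ is regular. The solution therefore lifts to this family along a small loop around the branch point, from any initial point of the fibre. The lifts do not close up, which is a contradiction.

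\section{Calculation of $\bD^2$ from One Meromorphic Solution}

Let $u$ and $k$ be as in Theorem~\ref{B}. Then $L$ is a field of algebroid functions and $v=d/dt$. The solution is a point of $S$ with algebroid coordinates, and it lies on no curve defined over $\K$.

\subsection{Characteristic Functions}

We recall the standard formalism; see \cite{NW} for Nevanlinna theory on coverings and \cite[Chapter~2]{BG} for Weil functions. Any finite set of elements of $L$ is meromorphic on a finite covering $\Sigma\to\C$ defined by an element of $\K$. The counting function of its ramification is $s(r)$. The lemma on the logarithmic derivative gives
\begin{equation}\label{lld}
m(r,g'/g)=s(r),\qquad g\in L^*.
\end{equation}

To $z\in\Sigma$ one attaches two absolute values, $|g(z)|$ and $\exp(-\ord_zg)$. Suppose that $S$ is covered by finitely many affine sets, and that finitely many regular functions are chosen on each. By the Nullstellensatz there are finitely many $c_i\in\K$ with the following property. For each absolute value, there is a member of the covering on which all the chosen functions, evaluated at the solution, are bounded by
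\[
B=B_0\max(1,|c_1|,|c_2|,\dots).
\]
Here $B_0$ is a constant, which is $1$ for absolute values of the second kind. We always work in such a member, and we include among the chosen functions all those needed below.

The Weil function $\Lambda_W\ge0$ of a subscheme $W$ equals $-\log\max|g_j|+O(\log B)$, where the $g_j$ generate its ideal. Averaging over $|t|=r$ for the first kind of absolute value gives $m(r,W)$. Summing with the Nevanlinna weights for the second kind gives $N(r,W)$. Both are divided by the degree of $\Sigma$, and $T_W=m+N$. The terms $O(\log B)$ contribute $s(r)$.

Up to $s(r)$, the function $T_G$ of a divisor $G$ is additive, depends only on the linear equivalence class, and is non-negative for effective $G$. For an ample divisor $A$, one has $T(r,u)=O(T_A)+s(r)$.

\subsection{Estimates Near the Polar Divisor}

Fix an integer $n\ge2$. At a singular point~(\ref{local}) with $q=0$, the coordinate $y$ can be chosen so that
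\begin{equation}\label{sep}
Z(y)=\gamma y+\delta x^n,\qquad\gamma,\delta\in\cO,\quad\gamma(o)=\lambda .
\end{equation}
Indeed, suppose that $\beta(x,0)=bx^j+\cdots$ with $j\ge1$. Replacing $y$ by $y+bx^j/(\lambda-j\alpha_0)$ increases $j$. The denominator is non-zero because the point is reduced, and the term $f\partial$ contributes only in higher order.

Let $W$ be the union, over these points, of the subschemes with ideal $(y,x^n)$. Its length is $O(n)$. Let $\mu$ be the largest multiplicity of a component of $D$. Choose the affine covering so fine that the local formulae used below hold throughout its members, and that each member contains at most one singular point.

\begin{lemma}\label{est}
There are finitely many $g\in L^*$ such that, for every absolute value,
\[
\Lambda_D\le\sum_g\log^+|g'/g|+\frac{\mu}{n}\Lambda_W+O(\log B).
\]
\end{lemma}

\emph{Proof.} If $Z(g)/g=fg'/g$ is a unit, then $\log|1/f|\le\log|g'/g|+O(\log B)$. At a non-singular point of $D$, one of $g=1+x$ and $g=1+y$ has this property. At a singular point, $g=x$ has it if $\alpha_0\ne0$, and $g=y$ has it if $\alpha_0=0$ and $q>0$.

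In the remaining case $q=\alpha_0=0$. Then $\gamma$ is a unit and $fy'/y=\gamma+\delta x^n/y$. If $|\delta x^n/y|<|\gamma|/2$, the previous estimate holds with $g=y$. (For the second kind of absolute value, omit the factor $1/2$.) Otherwise $\log|y|\le n\log|x|+O(\log B)$, so that $\Lambda_W\ge n\log|1/x|-O(\log B)$. Since $f=x^p$, the inequality follows. \hfill$\square$

\medskip
Include among the $c_i$ the non-zero elements of the list $\alpha_0$, $\lambda$, $\lambda-j\alpha_0$ $(1\le j<n)$, together with their inverses. Call $z\in\Sigma$ \emph{ordinary} if $\Sigma$ is unramified at $z$ and all the $c_i$ are holomorphic there. The other points have counting function $s(r)$.

\begin{lemma}\label{ordinary}
For the absolute value of the second kind at an ordinary point, $\Lambda_D\le(\mu/n)\Lambda_W$.
\end{lemma}

\emph{Proof.} Suppose that $f$ vanishes at $z$. The generators $g$ of the coordinate ring are holomorphic at $z$, so all $Z(g)=fg'$ vanish there. The common zeros of $f$ and the $Z(g)$ are the singular points. By the Nullstellensatz, the affine set contains a singular point $o$, and the chosen functions which vanish at $o$ vanish at $z$.

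If $q>0$, then $\ord_zf\ge2$, so $fx'/x$ and $fy'/y$ vanish at $z$. Their values are $\alpha_0(z)$ and $\lambda(z)$, which are not both zero. Hence $q=0$.

Suppose that $j=\ord_zy<n\ord_zx$. By Equation~(\ref{sep}), the values of $fx'/x$ and $fy'/y$ at $z$ are again $\alpha_0(z)$ and $\lambda(z)$. Therefore $\ord_zf=\ord_zx=1$ and $\lambda(z)=j\alpha_0(z)$, with $1\le j<n$. This is excluded at an ordinary point. So $\ord_zy\ge n\ord_zx$, which is the assertion. \hfill$\square$

\subsection{The Global Inequality}

\begin{theorem}\label{zeroB}
Under the conditions of Theorem~{\rm\ref{B}}, $\bD^2=0$.
\end{theorem}

\emph{Proof.} On the circles, use Lemma~\ref{est} and Equation~(\ref{lld}). At ordinary points, use Lemma~\ref{ordinary}. At the other points use Lemma~\ref{est}, noting that the order of a pole of $g'/g$ is at most the degree of $\Sigma$. The result is
\[
T_D\le\frac\mu n\,T_W+s(r).
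\]
Since $h^0(lA)$ grows like $l^2$, there is a divisor in $|lA|$ which contains $W$, with $l=O(\sqrt n)$. The solution does not lie on it, so $T_W\le lT_A+s(r)$. Thus
\[
T_D\le c\,n^{-1/2}\,T_A+s(r),
\]
with $c$ independent of $n$.

If $\bD^2>0$, then $D\ge\pi^*\bD$ is big, and $bD-A$ is linearly equivalent to an effective divisor for some $b$. Hence $T_A\le bT_D+s(r)$. For large $n$ this gives $T_A=s(r)$, and so $T(r,u)=s(r)$, which is absurd. \hfill$\square$

\medskip
To deduce Theorem~\ref{B} from Theorem~\ref{alg}, consider case (II$'$). Suppose that $v$ has a non-zero polar divisor on the curve of $L_0$. This divisor is ample, and on a curve $Z$ has no singular points. The proofs of the two lemmas therefore apply with $W$ empty. For $g\in L_0\setminus\K$ they give, outside a set of finite measure,
\[
T(r,g)=O\Bigl(\sum T(r,c_i)+\log r+\log^+T(r,g)\Bigr).
\]
So $g$ is algebraic if $k=\C(t)$, and small in the other case. In both cases $g\in\K$, a contradiction.

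\section{Transformations to Normal Form}

In this section Theorem~\ref{alg} is proved. If $\bD=0$, then $\bS$ is smooth by Proposition~\ref{nef}(a), and the equation is of type (I). So let $\bD\ne0$ and $\bD^2=0$. Since $\bD$ is nef, $\bD\cdot C=0$ for each of its components.

\subsection{Reduction to First-Order Equations}

\begin{proposition}\label{fib}
If $\bS\setminus\bD$ carries a non-constant regular function $g$, then the equation is of type {\rm(II$'$)}.
\end{proposition}

\emph{Proof.} A general level curve of $g$ is linearly equivalent to a divisor supported on $\bD$. Its intersection number with $\bD$ is thus zero, so it is disjoint from $\bD$. Hence $g$ is a morphism to $\mathbb P^1$, and $\bD$ lies in fibres. The function $v(g)$ is regular on the general fibre, which is complete, so it is algebraic over $\K(g)$. The algebraic closure $L_0$ of $\K(g)$ in $L$ is therefore $v$-stable. Finally, $v$ is regular on the generic fibre. \hfill$\square$

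\begin{proposition}\label{trans}
If a component $C$ of $\bD$ is not invariant, such a function $g$ exists.
\end{proposition}

\emph{Proof.} Proposition~\ref{nef}(b) gives $C^2\ge0$. Since $\bD\cdot C=0$, it follows that $C^2=0$ and that $C$ meets no other component. Equality holds in (b). So, in each chart, a local equation $x$ of $C$ is a coordinate and $x^mv(x)$ is a unit, where $m$ is the multiplicity of $C$.

Let $I=(x)$. For every $j\ge0$, the derivation $v$ induces an isomorphism
\[
I^{j+m+1}/I^{j+m+2}\longrightarrow I^j/I^{j+1}.
\]
Hence the completion along $C$ contains a unique $\theta\in I^{m+1}$ with $v(\theta)=1$, and $\theta$ generates $I^{m+1}$. By uniqueness, these local functions agree on overlaps and descend from the charts.

The polar parts of $\theta^{-1},\theta^{-2},\dots$ are linearly independent sections of $\cO(*C)/\cO$. Since $H^1(\bS,\cO)$ is finite-dimensional, some non-zero combination of them is the polar part of a rational function with poles only on $C$. \hfill$\square$

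\subsection{Curves of Canonical Type}

From now on, all components of $\bD$ are invariant and $\cO(\bS\setminus\bD)=\K$. Recall that an effective divisor $Y$ on a smooth surface is of \emph{canonical type} if $K\cdot\Gamma=Y\cdot\Gamma=0$ for each of its components $\Gamma$.

\begin{lemma}\label{cantype}
There is a model, again denoted by $S$, with a non-zero divisor $P$ of canonical type such that:
\begin{enumerate}
\item[{\rm(a)}] $v$ is regular on $X=S\setminus P$, and $\cO(X)=\K$;
\item[{\rm(b)}] every irreducible curve $\Gamma$ with $P\cdot\Gamma=0$ has $K_S\cdot\Gamma\ge0$;
\item[{\rm(c)}] every non-rational component of $P$ is an invariant component of $D_S$.
\end{enumerate}
\end{lemma}

\emph{Proof.} Each intersection of two components of $\bD$ is transversal and is a zero of $Z$. Equation~(\ref{adj}) therefore gives $(K_{\bS}+\bD_{\rm red})\cdot C\le0$ for each component $C$. Summing with multiplicities, one finds $K_{\bS}\cdot\bD\le0$.

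On the minimal resolution of $\bS$, let $P$ be a positive multiple of the pull-back of $\bD$ with integer coefficients. It is nef, $P^2=0$, and (a) holds. So does (c), because the exceptional curves of quotient singularities are rational. Since $h^0(nP)=1$ for all $n\ge0$, the Riemann--Roch theorem excludes $K\cdot P<0$. Hence $K\cdot P=0$.

Contract $(-1)$-curves orthogonal to $P$ as long as there are any. Each is contained in $P$ or disjoint from it, so all these properties persist. If now $P\cdot\Gamma=0$, the Hodge index theorem shows that $\Gamma^2<0$ or that $\Gamma$ is numerically proportional to $P$. In either case $K\cdot\Gamma\ge0$. As $K\cdot P=0$, equality holds for the components of $P$. \hfill$\square$

\medskip
Let $Y$ be a connected component of $P$, divided by the greatest common divisor of its multiplicities. It is of canonical type and numerically proportional to $P$.

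\begin{lemma}
The surface $S$ is rational or ruled.
\end{lemma}

\emph{Proof.} Otherwise there is an effective pluricanonical divisor. It is orthogonal to $P$ and contains every $(-1)$-curve. By (b), $S$ is then minimal, so $K$ is nef. The Hodge index theorem gives $K\equiv cY$ with $c\ge0$. For small rational $\eta>0$, the divisor $K+\eta Y$ is semi-ample, by the abundance theorem for log surfaces \cite{Fu}. It defines a fibration over a curve which contracts $Y$. Since $Y^2=0$, the support of $Y$ is a whole fibre. This contradicts $\cO(X)=\K$. \hfill$\square$

\subsection{The Picard Equation}

\begin{proposition}
If $S$ is ruled over a curve $E$ of positive genus, the equation is of type {\rm(I)} or {\rm(III)}.
\end{proposition}

\emph{Proof.} As $K\cdot Y=0$, the divisor $Y$ is not numerically proportional to a fibre, so one of its components dominates $E$. By adjunction, $Y$ is then a smooth elliptic curve, $E$ is elliptic, and $Y\to E$ is \'etale. By (c), $T_Y(mY)$ has a non-zero section for some $m\ge1$. So the normal bundle $\mathcal N$ of $Y$ is torsion.

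The surface $S'=S\times_EY$ has a section $\sigma$ with normal bundle $\mathcal N$, and the pull-back of $P$ is numerically proportional to $\sigma$. A reducible fibre would contain a $(-1)$-curve disjoint from $\sigma$, whose image in $S$ would violate (b). Thus $S'$ is the projectivisation of an extension of $\mathcal N$ by $\cO$.

If this extension were split, $S'\setminus\sigma$ would carry a non-constant function. Its symmetric functions over $S$ would lie in $\cO(X)=\K$, which is impossible. Hence $\mathcal N$ is trivial and $S'\setminus\sigma$ is a non-trivial $\mathbb G_a$-torsor. Such a torsor contains no complete curve, since averaging one over the fibres would give a section. The preimage of $P$ is therefore $\sigma$. It follows that $S'=S$, and that $X$ is a non-trivial $\mathbb G_a$-torsor over $E$. As $h^1(E,\cO)=1$, this determines the variety $X$: it is the universal vector extension of $E$.

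Write $E$ as $V^2=U(U-1)(U-\varphi)$. Since $X$ is an algebraic group and $\cO(X)=\K$, every vector field on $X$ is translation-invariant. If $\varphi'=0$, then $v$ differs from the trivial derivation by such a field. Both extend to $S$, and we have type (I).

If $\varphi'\ne0$, then $X$ is the space of first jets of sections of $E$. Analytically it is the quotient of $\C^2\ni(w,w_1)$ by the lattice of pairs $(\Omega,\Omega')$, where $\Omega$ runs over the periods of $dU/V$. The system formed by $w'=w_1$ and Equation~(\ref{pic}) with $g=0$ is a regular algebraic derivation of $X$ \cite{Man}. The derivation $v$ differs from it by $\xi_1\partial_w+\xi_2\partial_{w_1}$, with $\xi_1,\xi_2\in\K$. Eliminating $w_1=w'-\xi_1$ gives Equation~(\ref{pic}) with some $g\in\K$, and $L=\K(U,V,U')$. \hfill$\square$

\subsection{The Painlev\'e Equations}

Finally, let $S$ be rational.

\begin{lemma}
The divisor $Y$ is the only member of $|-K_S|$, and $X=S\setminus Y$.
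\end{lemma}

\emph{Proof.} By Riemann--Roch, $K+Y$ is linearly equivalent to an effective divisor $G$, possibly zero. Each component $\Gamma$ of $G$ is orthogonal to $P$, so $G\cdot\Gamma=K\cdot\Gamma\ge0$. Thus $G^2\ge0$, and the Hodge index theorem gives $G\equiv cY$ with $c\ge0$. Hence $-K\equiv(1-c)Y$ and $K^2=0$.

By Riemann--Roch again, there is $Y_0\in|-K|$. Numerical and linear equivalence coincide on $S$, and $h^0(nY)=1$ for all $n\ge0$. So $Y_0=(1-c)Y$ as divisors. The multiplicities of $Y$ are coprime, whence $c=0$. In the same way, $P$ is a multiple of $Y$. \hfill$\square$

\medskip
We have arrived at the surfaces classified by Sakai. Let $\omega$ be a $2$-form with polar divisor $Y$. We use the following facts.

\begin{proposition}[{\cite{Sa,Ok,STT}; see also \cite[\S2]{ST}}]\label{sakai}
Let $S$ be a smooth projective rational surface over $\C$ whose only anticanonical divisor $Y$ is of canonical type, and let $X=S\setminus Y$. The periods of $\omega$ over $H_2(X,\mathbb Z)$ are not all zero.
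\begin{enumerate}
\item[{\rm(1)}] If $Y$ is not of type $D^{(1)}_4,\dots,D^{(1)}_8,E^{(1)}_6,E^{(1)}_7,E^{(1)}_8$, the marked surface is determined by these periods, taken up to a common factor.
\item[{\rm(2)}] For each of these eight types, $X$ is a space of initial conditions $X(\mathbf a;\varphi)$ of the corresponding Painlev\'e equation, with parameters $\mathbf a$ at time $\varphi$. These spaces form an algebraic family over $\mathbb Q$, on which the Painlev\'e vector field is regular. The periods of the standard form $\omega$ are affine functions of $\mathbf a$, and they span all such functions, including the constants.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{unique}
There is $\kappa\in\K$ such that every period $\Pi(t)$ of $\omega$ satisfies $\Pi'=\kappa\Pi$. Moreover, $v$ is the only regular derivation of $X$ which extends $d/dt$.
\end{lemma}

\emph{Proof.} Regard $X$ as a family over a small disc. Since $\cO(X)=\K$, the Lie derivative of the relative form $\omega$ along $v$ is $\kappa\omega$, with $\kappa\in\K$. Transporting compact cycles by the local flow of $v$ gives $\Pi'=\kappa\Pi$.

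Some period is non-zero, so $\kappa$ is the same for every regular extension of $d/dt$. The difference $\xi$ of two extensions therefore preserves $\omega$, and $i_\xi\omega$ is a closed regular $1$-form. The components of $Y$ are independent in $\operatorname{Pic}S$, so $H^1_{\rm dR}(X)=0$. Thus $i_\xi\omega$ is the differential of an element of $\cO(X)=\K$, and $\xi=0$. \hfill$\square$

\medskip
The proof of Theorem~\ref{alg} can now be finished. In case (1) of Proposition~\ref{sakai}, Lemma~\ref{unique} shows that the surfaces $S_t$ are all isomorphic. The Kodaira--Spencer class then vanishes, so $d/dt$ has a regular extension to $S$. By uniqueness this extension is $v$, and we have type (I).

In case (2), $X\cong X(\mathbf a;\varphi)$ with $\mathbf a$ and $\varphi$ defined over $\K$. Indeed, this statement is algebraic, and $\K$ is abstractly isomorphic to $\C$. Take the standard form $\omega$. The constant $1$ is a combination of periods, so $\kappa=0$. Consequently $\mathbf a$ is constant. The Painlev\'e system in the variable $\varphi(t)$ is then a regular extension of $d/dt$ to $X$, and so it coincides with $v$. This is type (IV) if $\varphi'\neq0$, and type (I) otherwise. \hfill$\square$

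\begin{remark}
Equation~(\ref{dp3}) is the normal form obtained when $Y$ is of type $D_7^{(1)}$. \hfill$\blacksquare$
\end{remark}

\section*{Appendix: Growth of Meromorphic Solutions}

Here Theorem~\ref{Cgrowth} is proved. If $u$ satisfies a first-order equation over $\C(t)$, it has finite order by Gol'dberg's theorem \cite{La}. Otherwise Theorem~\ref{B} applies with $k=\C(t)$.

The desired bound is preserved by algebraic operations and differentiation, so it suffices to prove it for the functions in the normal forms. On each end of $\Sigma$, after replacing $t$ by a power of $t$, these are meromorphic for $|t|\ge r_0$. The coefficients are meromorphic at infinity. The letter $c$ denotes a constant which may increase from one occurrence to the next.

\medskip\noindent
\emph{Type {\rm(I)}.} Embed $S$ in a projective space. In a standard affine chart where the coordinates of the solution are bounded, their derivatives are $O(|t|^c)$. So the Fubini--Study area grows polynomially, and the order is finite. The same argument applies to all elements of $L_0$ in type (II).

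\medskip\noindent
\emph{Type {\rm(IV)}.} As a function of $\varphi$, the solution $U$ is finitely branched around $\varphi_0=\varphi(\infty)$. It has at most an algebraic singularity there if $\varphi_0$ is not a fixed singular point. For the sixth equation the same holds at the fixed singular points, by Iwasaki's theorem \cite{Iw}.

Solutions of the first, second and fourth equations have finite order \cite{GLS}. For the third and fifth, $T(r,U\circ\exp)=O(e^{cr})$ \cite{Sh}. In every case $U$ takes each value $O(r^c)$ times in $r_0\le|t|\le r$. The order is finite by the second main theorem.

\medskip\noindent
\emph{Type {\rm(III)}.} Work in the sector $0\le\arg t\le2\pi$. The integral $w$ and the periods $\Omega_1,\Omega_2$ solve one homogeneous linear equation, of order at most three, with a regular singularity at infinity. So they are $O(|t|^c)$. The area of the period parallelogram is at least $|t|^{-c}$.

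At a point with $|t|\le r$ and $U\in\{0,1,\infty\}$, one therefore has $2w=n_1\Omega_1+n_2\Omega_2$ with integers $n_j=O(r^c)$. Each function $2w-n_1\Omega_1-n_2\Omega_2$ is a non-zero solution of the linear equation. That equation has bounded coefficients, so the function has at most two zeros in any disc of a fixed small radius. Hence $U$ takes these three values $O(r^c)$ times, and its order is finite.

\medskip\noindent
\emph{Type {\rm(II)}.} We first show that, for $h\in L_0$ and large $|t|$,
\begin{equation}\label{pw}
|h(t)|\le\exp|t|^c\qquad\text{or}\qquad|h(t)|\le|t|^c\,|t-t_*|^{-e},
\end{equation}
where $t_*$ is a pole of $h$, of order $e$, with $|t-t_*|\le1$.

If $|h(t)|$ exceeds a suitable power of $|t|$, the solution on the curve of $L_0$ lies in a coordinate disc $|x|<|t|^{-c}$ about a pole of $h$. In this disc $x^eh$ and $x'=b(t,x)$ are holomorphic and $O(|t|^c)$. If $b(t,0)\equiv0$, then $|x'/x|\le|t|^c$ there, and integration along a ray gives $|x|\ge\exp(-|t|^c)$. Otherwise $|b(t,0)|\ge|t|^{-c}$. Then, once $|x(t)|$ is less than a suitable negative power of $|t|$, the function $x$ has a simple zero $t_*$ with $|t-t_*|\le|t|^c|x(t)|$. This proves (\ref{pw}).

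The equation $x'=b(t,x)$ also shows that each Laurent coefficient of $h$ at $t_*$ is the value at $t_*$ of an algebraic function. This function depends only on the index of the coefficient and on the pole of $h$ on the curve.

Now apply Proposition~\ref{descent} to $L/L_0$. The genus is at most one, since otherwise there would be a constant outside $\C$.

In genus one, the solution gives a holomorphic map from a finite covering of $|t|\ge r_0$ to a fixed elliptic curve. The invariant differential pulls back to $g\,dt$, where $g$ is algebraic over $L_0$. This form and all its conjugates are holomorphic. So the $j$-th elementary symmetric function $h_j\in L_0$ of the conjugates of $g$ has only poles of order less than $j$. We have $|g|\le2\max|h_j|^{1/j}$, and each $h_j$ has $O(r^c)$ poles in $|t|\le r$. By (\ref{pw}), the area $\int|g|^2$ over $r_0\le|t|\le r$ is at most $\exp r^c$, as required.

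In genus zero, $L=L_0(w)$ by Tsen's theorem. After a M\"obius transformation,
\[
w'+w^2=Q,\qquad Q\in L_0 .
\]
Hence $m(r,w)\le m(r,Q)+m(r,w'/w)+O(1)$, and it remains to count the poles of $w$. Away from the poles of $Q$, they are simple with residue $1$. At the $O(r^c)$ poles of $Q$, comparison of Laurent series shows that $w$ has a pole of bounded order and residue $O(r^c)$.

By (\ref{pw}), the region $r<|t|<2r$ contains an annulus of width $r^{-c}$ on which $|Q|\le H=\exp r^c$. There $(1/w)'=1-Q/w^2$. So, in the middle half of the annulus, a point with $|w|>10\sqrt H$ lies within $2/|w|$ of a pole of $w$, and the poles are at least $H^{-1/2}/10$ apart. One can therefore choose a circle in the annulus on which $|w|\le\exp r^c$. Integrating $w$ over this circle shows that $w$ has at most $\exp r^c$ poles in $|t|\le r$.

This gives $T(r,w)\le\exp r^c$ outside a set of finite measure. By monotonicity the bound holds for all large $r$. \hfill$\square$

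\end{document}
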